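# The Feigin–Loktev conjecture on fusion products is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Loktev conjectured that fusion products of modules over a current algebra $\mathfrak g[t]$, with $\mathfrak g$ simple, are associative and independent of the evaluation points. We disprove both statements for every simple $\mathfrak g$. For all but finitely many $\mathfrak g$, even the graded character of a fusion product of *irreducible* modules can depend on the points. In type $A$ this dependence is universal: the graded character can be made to jump along any affine-invariant hypersurface defined over $\mathbb Q$.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra. Let $M_1,\dots,M_n$ be finite-dimensional graded $\mathfrak g[t]$-modules with cyclic vectors $v_i$. The main case is $M_i=V(\lambda_i)$, an irreducible $\mathfrak g$-module with its highest weight vector, on which $t\mathfrak g[t]$ acts by zero.

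Write $M^z$ for the twist of $M$ by $t\mapsto t+z$, and $\mathrm{Conf}_n$ for the set of $n$-tuples of distinct complex numbers. For $z\in \mathrm{Conf}_n$, the module $\bigotimes M_i^{z_i}$ is generated by $v=\bigotimes v_i$, so it is filtered by the subspaces $F_d=U(\mathfrak g[t])_{\le d}\,v$. The associated graded module is the *fusion product* $M_1^{z_1}*\dots*M_n^{z_n}$.

**Conjecture** (Feigin–Loktev [FL, Conjecture 1.8]). *(i) Up to isomorphism, the fusion product does not depend on $z$. (ii) It is associative: every iterated fusion product of $M_1,\dots,M_n$ is isomorphic to the $n$-fold one.*

The graded character takes its generic value on a dense open subset of $\mathrm{Conf}_n$. We call the complement the *jump locus*. The weakest form of (i), also stated in [FL, §1.2], is that the jump locus is always empty.

### Previous results

Independence of $z$ is known in the following cases:

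- irreducible $\mathfrak{sl}_2$-modules [FL], with defining relations given in [CV];
- fundamental $\mathfrak{sl}_n$-modules [CL];
- families of Demazure modules of a common level [FoL];
- Kirillov–Reshetikhin modules [AK, DK, N];
- further families treated in [KL, D].

For superalgebras, Brito, Calixto and Macedo proved it for generalized Kac modules of $\mathfrak{sl}(1|2)$ [BCM]. That result is the starting point of this paper. Khoroshkin and Makedonskyi recently proved independence and associativity for Garsia–Haiman modules. In October and November 2026 they recorded both parts of the conjecture as open in general [KM1, KM2].

### New results

**Theorem A.**

1. *Let $\mathfrak g=\mathfrak{so}_8$, with outer nodes $1,2,3$ and central node $0$. Consider the list*
$$V(\omega_1),\,V(\omega_1),\,V(\omega_2),\,V(\omega_2),\,V(\omega_3),\,V(\omega_3),$$
*followed by $61$ copies of $V(12\omega_0)$ and $61$ copies of $V(12\rho)$. Its jump locus contains every $z\in\mathrm{Conf}_{128}$ for which*
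$$(t-z_1)(t-z_2),\qquad (t-z_3)(t-z_4),\qquad (t-z_5)(t-z_6)$$
*are linearly dependent. For example, it contains every $z$ beginning with $(1,-1,2,-2,3,-3)$.*
2. *Some list of irreducible modules has a nonempty jump locus in each of the types $A_r$ $(r\ge38)$, $B_r$ and $C_r$ $(r\ge39)$, $D_r$ $(r\ge4)$, $E_6$, $E_7$ and $E_8$.*

Two-fold fusion products do not depend on the points (§2), so neither do their iterates. Theorem A therefore disproves both (i) and (ii) for irreducible modules.

The jump locus of a list of irreducible modules is defined over $\mathbb Q$ and is invariant under $z_i\mapsto az_i+b$. These are the only restrictions on the hypersurfaces that such loci contain.

**Theorem B (universality).** *Let $m\geq 3$, and let $P\in\mathbb Z[z_1,\dots,z_m]$ be nonzero, homogeneous and invariant under simultaneous translation. Then there are $r$, $n\ge m$, and $n$ irreducible $\mathfrak{sl}_{r+1}$-modules whose jump locus contains*
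$$\{z\in \mathrm{Conf}_n : P(z_1,\dots,z_m)=0\}.$$

*Consequently, for $z\in\mathrm{Conf}_m$ the following are equivalent:*

- *for some list of irreducible modules, every extension of $z$ lies in the jump locus;*
- *the ratios $(z_i-z_1)/(z_2-z_1)$, $3\le i\le m$, are algebraically dependent over $\mathbb Q$.*

In the generality in which it was stated, the conjecture fails for every $\mathfrak g$, with the least possible number of factors.

**Theorem C.** *For every simple $\mathfrak g$, including $\mathfrak{sl}_2$, there are graded quotients $M_-,M_+,M_0$ of a local Weyl module, with highest weight cyclic vectors, that have the following properties.*

1. *The graded character of $M_-^{z_1}*M_-^{z_2}*M_0^{z_3}$ at any point with $2z_3=z_1+z_2$ differs from its graded character at any point with $2z_3\ne z_1+z_2$.*
2. *The modules $(M_-*M_+)*M_0$ and $M_-*(M_+*M_0)$ have different graded characters.*

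The main idea is Theorem 3.1. Adding many factors of large highest weight has the effect of replacing the original factors by their weighted PBW degenerations. When these degenerations are monomial, the graded character records Hilbert functions of finite sets of points whose coordinates are the $z_i$. Such points can move into special position while the $z_i$ stay distinct. The proof of Theorem C is independent of this and uses Birkhoff interpolation.

## 2. Conventions

Let $R^+$ be the set of positive roots and $\mathfrak b=\mathfrak h\oplus\mathfrak n^+$ the Borel subalgebra. Let $\mathfrak n=\bigoplus_{\alpha\in R^+}\mathbb Cf_\alpha$ be the opposite nilradical. The support of a root is the set of nodes that occur in it. We write $[n]=\{1,\dots,n\}$.

All our cyclic vectors $v_i$ are weight vectors killed by $\mathfrak n^+[t]$ and $t\mathfrak h[t]$. By the PBW theorem, $F_d=U(\mathfrak n[t])_{\le d}\,v$. If $v$ has weight $\lambda$, we normalize the graded character as
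$$\chi=\sum_{\beta,d}\dim (F_d/F_{d-1})_{\lambda-\beta}\;q^de^{-\beta}.$$

**Semicontinuity.** The number $\dim(F_d)_{\lambda-\beta}$ is the rank of a matrix whose entries are polynomials in $z$. For irreducible modules these polynomials can be taken over $\mathbb Q$. Such a rank never exceeds its generic value, and we say that it *drops* where it is smaller. The jump locus is the set where at least one of these ranks drops.

**Affine invariance.** The substitutions $t\mapsto at+b$ preserve $U(\mathfrak g[t])_{\le d}$. Translations induce the identity on the associated graded algebra, and a graded module is isomorphic to its twist by $t\mapsto at$. So the fusion product is unchanged by $z_i\mapsto az_i+b$. In particular, $M*M'$ is well defined and commutative.

**Subdiagrams.** Let $\mathfrak g'\subset\mathfrak g$ correspond to a connected subdiagram. Then $U(\mathfrak g')v_\lambda\subset V(\lambda)$ is irreducible. If $\beta$ is supported on the subdiagram, then $U(\mathfrak n[t])_{-\beta}=U(\mathfrak n'[t])_{-\beta}$. Hence the jump locus of a list of irreducible $\mathfrak g'$-modules lies in that of any list of irreducible $\mathfrak g$-modules whose highest weights extend theirs.

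**Lowest forms.** Let $\mathcal E$ be a finite-dimensional space of series in a graded vector space. We write $\mathrm{low}(\mathcal E)$ for the span of the lowest homogeneous components of its nonzero elements. It has the same dimension as $\mathcal E$. The dimension of $\mathrm{low}(\mathcal E)_{\le d}$ equals that of the image of $\mathcal E$ modulo terms of degree $>d$.

## 3. Reduction to finite sets of points

Fix a family $\mathcal J$ of sets of nodes. Put
$$\rho_J=\sum_{k\in J}\omega_k,\qquad \delta(\alpha)=\#\{J\in\mathcal J: J\cap\operatorname{supp}\alpha\neq\emptyset\}.$$
For $s\in\mathbb Z_{\ge0}^{R^+}$ write
$$x^s=\prod x_\alpha^{s_\alpha},\quad |s|=\sum s_\alpha,\quad \mathrm{wt}(s)=\sum s_\alpha\alpha,\quad \delta(s)=\sum s_\alpha\delta(\alpha).$$
To $\xi\in V(\lambda)^*$ attach the polynomial
$$\phi_\xi(x)=\Big\langle\xi,\exp\Big(\sum_\alpha x_\alpha f_\alpha\Big)v_\lambda\Big\rangle .$$
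We call $\lambda$ *monomial, with exponent set $\Sigma(\lambda)$,* if $V(\lambda)^*$ has a weight basis $\{\xi_s\}_{s\in\Sigma(\lambda)}$ such that
$$\phi_{\xi_s}=x^s+\big(\text{a combination of monomials }x^{s'}\text{ with }\delta(s')>\delta(s)\big).\tag{1}$$

Let $\lambda_1,\dots,\lambda_n$ be monomial and let $z\in\mathrm{Conf}_n$. Introduce variables $y_{\alpha,j}$ for $j\ge0$, graded by *order*, where $y_{\alpha,j}$ has order $j$. Put $y_\alpha(t)=\sum_jy_{\alpha,j}t^j$. Let $\mathcal E_s(z)$ be the span of the series
$$y(z_1)^{s_1}\cdots y(z_n)^{s_n},\qquad s_i\in\Sigma(\lambda_i),\quad s_1+\dots+s_n=s.\tag{2}$$
Let $H_s(z;q)$ be the Hilbert series of $\mathrm{low}(\mathcal E_s(z))$ with respect to order, and put $h_s(z;d)=\dim\mathrm{low}(\mathcal E_s(z))_{\le d}$.

**Theorem 3.1.** *Let $L\geq1$ and $K>(n-1)L$. Form the fusion product of $V(\lambda_1)^{z_1},\dots,V(\lambda_n)^{z_n}$ together with $K$ copies of $V(L\rho_J)$ for each $J\in\mathcal J$, placed at any further distinct points. Modulo terms $e^{-\beta}$ with $\beta$ of height $>L$, its graded character is*
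$$\prod_{\alpha\in R^+}\prod_{j=0}^{K\delta(\alpha)-1}\frac1{1-q^je^{-\alpha}}\;\cdot\;\sum_s q^{K\delta(s)}e^{-\mathrm{wt}(s)}H_s(z;q).\tag{3}$$

*Proof.* Let $M=\bigotimes_i V(\lambda_i)^{z_i}$, and let $S=\bigotimes_bV(L\rho_{J_b})^{w_b}$ be the product of the added factors. Denote their cyclic vectors by $v_M$ and $v_S$.

**Step 1: the tensor product is induced.** Let $\mathfrak n_J$ be the subalgebra spanned by the $f_\alpha$ whose support is disjoint from $J$. Put
$$\mathfrak a=\{x\in\mathfrak n[t]:x(w_b)\in\mathfrak n_{J_b}\text{ for all }b\}=\bigoplus_\alpha f_\alpha\otimes p_\alpha\mathbb C[t].$$
Here $p_\alpha$ is the product of the $t-w_b$ for which $J_b$ meets $\operatorname{supp}\alpha$. Thus $\deg p_\alpha=K\delta(\alpha)$ and $p_\alpha(z_i)\ne0$.

The subalgebra $\mathfrak a$ kills $v_S$. So there is a homomorphism
$$U(\mathfrak n[t])\otimes_{U(\mathfrak a)}M\longrightarrow M\otimes S,\qquad u\otimes m\mapsto u(m\otimes v_S).\tag{4}$$
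It is surjective, because its image contains the cyclic vector.

The standard presentation
$$V(\lambda)=U(\mathfrak n)\Big/\sum_kU(\mathfrak n)f_{\alpha_k}^{\langle\lambda,\alpha_k^\vee\rangle+1}$$
shows that $V(L\rho_J)$ agrees with $U(\mathfrak n)/U(\mathfrak n)\mathfrak n_J$ in heights $\le L$. In these heights, both sides of (4) therefore have the normalized character of $M$ multiplied by $\prod_\alpha(1-e^{-\alpha})^{-K\delta(\alpha)}$. Hence (4) is bijective in heights $\le L$.

Give the basis element $f_\alpha\otimes p_\alpha t^j$ of $\mathfrak a$ the degree $K\delta(\alpha)+j$. These elements, together with the $f_\alpha\otimes t^j$ for $j<K\delta(\alpha)$, form a basis of $\mathfrak n[t]$ adapted to the degree filtration. By the PBW theorem,
$$U(\mathfrak n[t])_{\le d}=\bigoplus_u u\,U(\mathfrak a)_{\le d-\deg u},$$
where $u$ runs over ordered monomials in the second family. So, in heights $\le L$, the graded character equals the product in (3) times the graded character of the filtration
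$$F'_d=U(\mathfrak a)_{\le d}\,v_M\subset M.$$

**Step 2: dualizing.** For $\xi\in M^*$ put
$$\Phi_\xi=\Big\langle\xi,\exp\Big(\sum_{\alpha,j}y_{\alpha,j}\,f_\alpha\otimes p_\alpha t^j\Big)v_M\Big\rangle,\qquad \deg y_{\alpha,j}=K\delta(\alpha)+j.$$
The coefficients of $\Phi_\xi$ are the values of $\xi$ on symmetrized PBW monomials applied to $v_M$. Hence $\xi$ kills $F'_d$ exactly when $\Phi_\xi$ has no term of degree $\le d$. Weight by weight, the graded character of $F'$ is therefore the Hilbert series of $\mathrm{low}\{\Phi_\xi\}$ with respect to degree.

For $\xi=\xi_{s_1}\otimes\dots\otimes\xi_{s_n}$ and $s=\sum s_i$, condition (1) gives
$$\Phi_\xi=\prod_i\phi_{\xi_{s_i}}\big((p_\alpha(z_i)y_\alpha(z_i))_\alpha\big)=c\prod_iy(z_i)^{s_i}+\big(\text{terms of degree}\ge K\delta(s)+K\big),\tag{5}$$
with $c\neq0$.

**Step 3: the error terms do not contribute.** Set $y_{\alpha,j}=0$ for $j\ge n$. By the Vandermonde determinant, the $y_\alpha(z_i)$ become independent variables, so the series (2) become distinct monomials in them. It follows that the series (2) are linearly independent. It also follows that every nonzero element of $\mathcal E_s(z)$ has a term of order at most $(n-1)|s|$.

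Suppose that $\mathrm{wt}(s)$ has height $\le L$. Then $(n-1)|s|<K$. So every nonzero element of $\mathcal E_s(z)$ has its lowest form in degree $<K\delta(s)+K$, and the error terms in (5) do not change that form. Thus $\mathrm{low}\{\Phi_\xi\}$ contains $\mathrm{low}(\mathcal E_s(z))$.

The sum of these subspaces is direct, since different $s$ give different multidegrees in the groups of variables $(y_{\alpha,j})_{j\geq 0}$. In each weight of height $\le L$, this sum has the same dimension as $M^*$. It is therefore all of $\mathrm{low}\{\Phi_\xi\}$ in those weights, which proves (3). ∎

Let $X\subset R^+$, and write $\mathbf 1_X$ for its indicator function. Call a colouring $c:X\to[n]$ *admissible* if $\mathbf 1_{c^{-1}(i)}\in\Sigma(\lambda_i)$ for all $i$. Put
$$Z_X(z)=\{(z_{c(\alpha)})_{\alpha\in X}:c\text{ admissible}\}\subset\mathbb C^X.$$
Let $h_X(z;d)$ be the dimension of the space of functions on $Z_X(z)$ given by polynomials of degree $\le d$ in the coordinates $t_\alpha$.

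**Corollary 3.2.** *Suppose that $h_X(z;d)$ drops at $z^*$ for some $d$, and that $L$ is at least the height of $\sum_{\alpha\in X}\alpha$. Then every extension $(z^*,w)$ of $z^*$ lies in the jump locus of the list in Theorem 3.1.*

*Proof.* For $s=\mathbf 1_X$, the series (2) are $\prod_{\alpha\in X}y_\alpha(z_{c(\alpha)})$ with $c$ admissible. The coefficient of $\prod y_{\alpha,j_\alpha}$ is the value of $\prod t_\alpha^{j_\alpha}$ at the corresponding point of $Z_X(z)$. Hence $h_{\mathbf 1_X}=h_X$.

By (3), the graded character determines the sums
$$\sum_{\mathrm{wt}(s)=\mathrm{wt}(\mathbf 1_X)}h_s\big(z;D-K\delta(s)\big),\qquad D\ge0.$$
Each summand is the rank of a polynomial matrix in $z$. If one summand drops, so does the sum. ∎

## 4. Type $D_4$: proof of Theorem A(1)

Take $\mathcal J=\{\{0\},\{0,1,2,3\}\}$. Then $\delta=1$ on $\alpha_1,\alpha_2,\alpha_3$, and $\delta=2$ on all other positive roots. Let $\theta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$ be the highest root.

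We first check that $\omega_k$ is monomial for $k=1,2,3$. The eight weights of $V(\omega_k)$ are $\omega_k-\gamma$, where $\gamma$ is $0$, or one of the six roots whose support contains $k$, or $\alpha_k+\theta$.

- If $\gamma$ is one of the six roots, then $x_\gamma$ occurs in the matrix coefficient, because $f_\gamma v\ne0$. Any other monomial of weight $\gamma$ has $\delta\ge3$.
- If $\gamma=\alpha_k+\theta$, then $x_{\alpha_k}x_\theta$ is the only monomial of weight $\gamma$ with $\delta\le3$. It occurs because $f_{\alpha_k}$ and $f_\theta$ commute and $f_{\alpha_k}f_\theta v\ne0$.

So $\omega_k$ is monomial. Its lowest monomials are $1$, the six $x_\gamma$, and $x_{\alpha_k}x_\theta$.

Take $(\lambda_1,\dots,\lambda_6)=(\omega_1,\omega_1,\omega_2,\omega_2,\omega_3,\omega_3)$ and
$$X=\{\alpha_1,\alpha_2,\alpha_3,\beta_{12},\beta_{23},\beta_{31}\},\qquad\beta_{kl}=\alpha_0+\alpha_k+\alpha_l .$$
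The sum of these roots has height $12$, so we may take $L=12$ and $K=61$.

Since $\theta\notin X$, an admissible colouring uses each colour at most once, and hence exactly once. The root $\alpha_k$ takes one of the two colours of weight $\omega_k$. Denote the parameters of the three remaining colours by
$$a\in\{z_1,z_2\},\qquad b\in\{z_3,z_4\},\qquad c\in\{z_5,z_6\}.$$
The coordinates at $(\beta_{12},\beta_{23},\beta_{31})$ are then $(a,b,c)$ or $(b,c,a)$. Put $\sigma=1$ in the first case and $\sigma=-1$ in the second. Thus $Z_X(z)$ has $16$ points, indexed by $(a,b,c,\sigma)$.

We have $t_{\alpha_1}=z_1+z_2-a$ and $2t_{\beta_{12}}=a+b+\sigma(a-b)$, and similarly for the other coordinates. So the functions of degree $\le1$ are spanned by
$$1,\quad a,\quad b,\quad c,\quad \sigma(a-b),\quad\sigma(b-c).$$
The functions of degree $\le2$ are therefore the functions $F+\sigma G$, where $F,G\in\mathbb C[a,b,c]$ have degree $\le2$ and $G$ vanishes on the line $a=b=c$. The pairs $(F,G)$ form a space of dimension $10+7$.

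Put $Q_k(t)=(t-z_{2k-1})(t-z_{2k})$. The function $F+\sigma G$ is zero exactly when $F$ and $G$ both lie in the span of $Q_1(a),Q_2(b),Q_3(c)$. This leaves a $3$-dimensional space of possible $F$. The possible $G$ correspond to linear relations among $Q_1,Q_2,Q_3$. Hence
$$h_X(z;2)=11+\dim\operatorname{span}(Q_1,Q_2,Q_3).$$
This equals $14$ generically, and $13$ when the $Q_k$ are dependent. Corollary 3.2 completes the proof. ∎

## 5. Type $A$

### 5.1. All weights are monomial

Let $\mathfrak g=\mathfrak{sl}_{r+1}$ with $r\ge2$, and write $[a,b]=\alpha_a+\dots+\alpha_b$. A *$k$-nest* is a possibly empty set of roots $[a_1,b_1],\dots,[a_p,b_p]$ with
$$a_1<\dots<a_p\le k\le b_p<\dots<b_1.$$
Let $\Sigma(\omega_k)$ be the set of indicator functions of $k$-nests. For $\lambda=\omega_{k_1}+\dots+\omega_{k_p}$, let $\Sigma(\lambda)$ be the Minkowski sum $\Sigma(\omega_{k_1})+\dots+\Sigma(\omega_{k_p})$. We use one published result.

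**Theorem** (Feigin–Fourier–Littelmann [FFL]). $|\Sigma(\lambda)|=\dim V(\lambda)$.

This is their basis theorem combined with the Minkowski property of the lattice points of their polytopes. The next lemma is a form of the monomial degeneration of [FFR, FFFM]. We prove it for the degree function that we need.

**Lemma 5.1.** *Let $\mathcal J$ consist of all two-element sets of nodes. Then every dominant $\lambda$ is monomial, with exponent set $\Sigma(\lambda)$.*

*Proof.* A root of height $h$ has
$$\delta=\binom r2-\binom{r-h}2=\tfrac12\big((2r-1)h-h^2\big).$$
Among monomials of a fixed weight, minimizing $\delta$ therefore means maximizing the sum of the squared heights.

The matrix coefficients of $V(\omega_k)$ are spanned by the minors of $\exp(\sum x_\alpha f_\alpha)$ with column set $[k]$ and some row set $T$. A term of such a minor is given by a bijection $\pi:[k]\to T$ with $\pi(i)\ge i$, together with a subdivision into roots of each nonempty interval $[i,\pi(i)-1]$.

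Subdividing strictly lowers the sum of squares. If $\pi(i)=j\le k$ with $i<j$, then replacing these two assignments by $i\mapsto\pi(j)$ and $j\mapsto j$ strictly raises it. So an optimal $\pi$ fixes $T\cap[k]$. By the rearrangement inequality, it maps $[k]\setminus T$ to $T\setminus[k]$ in reverse order. The optimal term is therefore unique, and it is a $k$-nest. Every $k$-nest arises in this way.

The embedding $V(\lambda)\subset\bigotimes_j V(\omega_{k_j})$ shows that products of these minors are matrix coefficients of $V(\lambda)$. So each $s\in\Sigma(\lambda)$ has a weight vector $\xi_s$ satisfying (1). These vectors are linearly independent. By the theorem above they form a basis. ∎

### 5.2. Encoding paths of subsets

Fix $n$ colours and a sequence of *stages* $(m_l,S_l)$, $1\le l\le N$, where
$$1\le m_l<n,\qquad |m_{l+1}-m_l|\le1,\qquad S_l\subset[n].$$
A *path* is a sequence $(A_l,i_l)_{l=1}^N$ such that:

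- $A_l\subset[n]$ has $m_l$ elements;
- $i_l\in A_l\cap S_l$;
- for $l<N$, one of $A_l,A_{l+1}$ contains the other.

Regard $z_{i_l}$ and $p_k(A_l)=\sum_{i\in A_l}z_i^k$ as functions on the set of paths, of degrees $1$ and $k$ respectively. Let $g(z;d)$ be the dimension of the space of functions given by polynomials of degree $\le d$ in them.

**Proposition 5.2.** *Put $r=N(n+1)+2$. There is a list of at least $n$ irreducible $\mathfrak{sl}_{r+1}$-modules with the following property. If $g(z;d)$ drops at $z^*\in\mathrm{Conf}_n$ for some $d$, then every extension of $z^*$ lies in the jump locus.*

*Proof.* **The construction.** Put
$$b_0=m_1,\qquad b_l=n-m_l+m_{l+1}\quad(0<l<N),\qquad b_N=n-m_N.$$
These numbers are positive and their sum is $nN$. Define $k_0=1$, $k_1=2$, and $k_{l+2}=k_{l+1}+b_l+1$ for $0\le l<N$. Then $k_{N+1}+b_N=r$.

Let $X$ consist of the simple roots $\alpha_{k_1},\dots,\alpha_{k_N}$ and the *blocks*
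$$B_l=\{[k_l,\,k_{l+1}+j]:1\le j\le b_l\},\qquad0\le l\le N.$$
Put $k(l,i)=k_l$ if $i\in S_l$, and $k(l,i)=k_l+1$ otherwise. Let $\lambda_i=\sum_{l=1}^N\omega_{k(l,i)}$. By Lemma 5.1 and Corollary 3.2, it suffices to show that $h_X$ drops wherever $g$ does.

**The admissible colourings.** Let $1\le l\le N$. The following three facts are read off from the endpoints.

- The roots of $X$ containing the node $k_l+1$ are those of $B_{l-1}\cup B_l$. The roots containing $k_l$ are these together with $\alpha_{k_l}$.
- No two roots of $B_{l-1}\cup B_l$ lie in a common nest.
- The root $\alpha_{k_l}$ forms a $k_l$-nest with every root of $B_{l-1}$, and with no root of $B_l$.

A colouring is admissible exactly when it comes from a partition of $X$ into $k(l,i)$-nests $\mathcal N_{l,i}$, with $\mathcal N_{l,i}$ coloured $i$. There are $nN$ nests and $nN$ block roots, so each nest contains exactly one block root.

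Let $A_l$ be the set of $i$ for which the block root of $\mathcal N_{l,i}$ lies in $B_{l-1}$. The multisets of colours on the blocks are then
$$A_1\ \text{ on }B_0,\qquad ([n]\setminus A_l)\uplus A_{l+1}\ \text{ on }B_l\ \ (0<l<N),\qquad [n]\setminus A_N\ \text{ on }B_N.\tag{6}$$
By induction on $l$, the colouring determines $A_l$, and $|A_l|=m_l$. The colour $i_l$ of $\alpha_{k_l}$ lies in $A_l\cap S_l$. Conversely, any such data $(A_l,i_l)$, with any arrangement of the multisets (6) on the blocks, give an admissible colouring.

**Imposing the inclusions.** Choose $G_l\subset B_l$ of size $\min(b_l,n)$. The group $\Gamma=\prod_l\mathrm{Sym}(G_l)$ permutes coordinates and preserves $Z_X(z)$. So $h_X(z;D)$ is a sum of ranks, one for each isotypic component of $\Gamma$. It is enough to show that one of these ranks drops.

Let $\Delta$ be the product of the Vandermonde polynomials of the sets $G_l$. The sign component of the polynomials of degree $\le d+\deg\Delta$ is
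$$\Delta\cdot\mathbb C[t_\alpha:\alpha\in X]^\Gamma_{\le d}.$$
Its rank on $Z_X(z)$ equals the rank of the invariants of degree $\le d$ on the subset where $\Delta\neq0$. This subset consists of the colourings that are injective on each $G_l$.

By (6), injectivity on $G_l$ for $0<l<N$ has the following meaning. If $b_l\le n$, it means $A_{l+1}\subset A_l$. If $b_l=n+1$, it means that $A_l\subset A_{l+1}$ and that the root of $B_l\setminus G_l$ has the colour in $A_{l+1}\setminus A_l$. On $G_0$ and $G_N$ it is automatic. So the $\Gamma$-orbits in this subset are exactly the paths.

The ring of invariants is generated by the power sums over each $G_l$ and by the remaining coordinates. On paths, each generator is an affine combination of the functions $z_{i_l}$ and $p_k(A_l)$ of the same degree. Conversely, $z_{i_l}$ is one of the generators, and
$$p_k(A_l)=\sum_{\alpha\in B_0\cup\dots\cup B_{l-1}}t_\alpha^k-(l-1)\sum_{i=1}^nz_i^k$$
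is an invariant of degree $k$. The rank of the sign component is therefore $g(z;d)$. ∎

### 5.3. Proof of Theorem A(2)

Take $n=8$, $N=4$ and all $m_l=2$, so that $r=38$. With $I_k=\{2k-1,2k\}$, put
$$S_1=I_1\cup I_3,\quad S_2=I_1\cup I_4,\quad S_3=I_2\cup I_3,\quad S_4=I_2\cup I_4.$$
In a path, all the $A_l$ equal a single pair $A$ that meets every $S_l$. Such a pair has one element in each of $I_1,I_2$, or one element in each of $I_3,I_4$.

So there are eight paths. The vector $(z_{i_1},\dots,z_{i_4})$ equals $(a,a,b,b)$ or $(c,d,c,d)$, where $a,b,c,d$ are roots of $Q_1,Q_2,Q_3,Q_4$ respectively and $Q_k=(t-z_{2k-1})(t-z_{2k})$. Since $A=\{i_1,i_4\}$, the function $g$ is the ordinary affine Hilbert function of these eight points.

The points lie on two planes that meet in a line. Polynomials of degree $\le2$ restrict on the union of the planes to the $9$-dimensional space of pairs $(F(a,b),G(c,d))$ of degree $\le 2$ with $F(t,t)=G(t,t)$. The pairs vanishing at all eight points correspond to linear relations among the $Q_k$. Hence
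$$g(z;2)=5+\dim\operatorname{span}(Q_1,\dots,Q_4).$$
This drops from $8$ to $7$ at $(1,-1,2,-2,3,-3,4,-4)$. Proposition 5.2 gives the claim for $A_{38}$. Every other diagram in the statement contains $A_{38}$ or $D_4$, so the rest follows from §2. ∎

### 5.4. Proof of Theorem B

Put $u_i=(z_i-z_1)/(z_2-z_1)$, so that $u_1=0$ and $u_2=1$. On $\mathrm{Conf}_m$, the equation $P(z)=0$ is equivalent to $P(0,1,u_3,\dots,u_m)=0$.

**A determinant.** We follow Valiant [V]. Write $P(0,1,u_3,\dots,u_m)$ as a sum of monomials with coefficients $\pm1$, allowing repetitions. For each monomial take a directed cycle of length at least $2$, of odd length for the sign $+$ and of even length for the sign $-$. Label its edges by the variables of the monomial, padded with $1$'s. Join all the cycles at one common vertex, and put a loop labelled $1$ at every other vertex.

A cover of the vertices by disjoint cycles consists of one of the chosen cycles and loops. So the labelled adjacency matrix has determinant $P(0,1,u_3,\dots,u_m)$. Write this matrix as $(u_{\kappa(j,h)})_{1\le j,h\le\nu}$ with $\kappa(j,h)\in[m]$, and put $\kappa(0,h)=1$. The points
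$$\zeta_j=(z_{\kappa(j,1)},\dots,z_{\kappa(j,\nu)}),\qquad 0\le j\le\nu,$$
are then affinely independent exactly when $P(z)\ne0$.

**The stages.** Add the set of colours $W=\{0,\dots,\nu\}\times\{1,2\}$ to $[m]$. For $w=(j,\epsilon)\in W$, put $\kappa(w,h)=\kappa(j,h)$, and call $(j,3-\epsilon)$ the *twin* of $w$. Call a pair of colours *$h$-bad* if it meets $W$ and is not of the form $\{w,\kappa(w,h)\}$.

For $h=1,\dots,\nu$ in turn, take the stage $(1,W)$, followed by a stage $(2,\text{complement of }B)$ for each $h$-bad pair $B$. Let $N_2$ be the total number of stages of size two.

In a path, the first set is $\{w\}$ for some $w\in W$. Along the following stages of size two, the set is constant, contains $w$, and is not a bad pair. So it equals $\{w,\kappa(w,1)\}$. The next singleton lies in $W$, so it is $\{w\}$ again, and the pattern repeats.

A path thus consists of a colour $w\in W$ and, at each stage $(h,B)$ of size two, a choice of $i_{h,B}\in\{w,\kappa(w,h)\}\setminus B$. Therefore $g(z;1)-1$ is the dimension of the span of the differences of the vectors
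$$\big(z_w,\ (z_{\kappa(w,h)})_h,\ (z_{i_{h,B}})_{h,B}\big).$$

**The rank.** For each $(h,B)$, some pair $\{w,\kappa(w,h)\}$ is disjoint from $B$. If $B\subset W$, take any $w\notin B$. If $B=\{w',a\}$ with $a\in[m]$, take the twin of $w'$. For this $w$, the two choices of $i_{h,B}$ give paths that differ in that coordinate only.

So the span of the differences contains the last $N_2$ coordinate directions. Comparing twins shows that it also contains the first coordinate direction. Hence
$$g(z;1)=2+N_2+\dim\operatorname{span}(\zeta_1-\zeta_0,\dots,\zeta_\nu-\zeta_0).$$
This drops exactly where $P=0$. Proposition 5.2 proves the first assertion.

If the ratios $u_3,\dots,u_m$ of a configuration satisfy a relation over $\mathbb Q$, homogenizing it gives a polynomial $P$ to which this applies. If they satisfy none, extend the configuration so that all its ratios are algebraically independent. This extension lies in no proper affine-invariant closed subset defined over $\mathbb Q$, and hence in no jump locus. ∎

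## 6. Three factors: proof of Theorem C

Fix a simple root $\alpha$ and put $f_j=f_\alpha\otimes t^j$. In a module of highest weight $\lambda$, call the weight space of weight $\lambda-k\alpha$ *level $k$*. It is spanned by the products of $k$ of the commuting elements $f_j$, applied to $v$.

### 6.1. Fusion of cubic relations

Let $y(t)=\sum y_jt^j$, where $y_j$ has order $j$. Let $J$ be a space of cubic forms in $y_0,\dots,y_{r-1}$. We say that a graded highest weight module has *type $(r,J)$* if $f_jv=0$ for $j\ge r$, and the only relations among $f_0,\dots,f_{r-1}$ in levels $\le3$ are the elements of $J$, under the identification
$$y_j=f_{r-1-j}.$$

For $k\ge1$, the element $h_\alpha\otimes t^k$ acts by the derivation $y_j\mapsto-2y_{j-k}$, where $y_j=0$ for $j<0$. So a space of cubic forms is stable under $\mathfrak h[t]$ exactly when it is stable under the substitutions $y(t)\mapsto u(t)y(t)$, for all units $u\in\mathbb C[[t]]$. In particular, the space $J$ of a module of type $(r,J)$ has this property.

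**Lemma 6.1.** *Suppose that $M_i$ has type $(r_i,J_i)$, and put $r=\sum r_i$. Then $M_1^{z_1}*\dots*M_n^{z_n}$ has type*
$$\Big(r,\ \mathrm{low}\big(J_1(z_1)+\dots+J_n(z_n)\big)\Big).$$
*Here $y(t)=\sum_{j<r}y_jt^j$, and $J(z)$ is obtained from $J$ by the substitution $y_j\mapsto y^{(j)}(z)/j!$.*

*Proof.* Put $p=\prod(t-z_i)^{r_i}$ and
$$A=\mathbb C[t]/(p)=\bigoplus_i\mathbb C[t]/(t-z_i)^{r_i}.$$
In levels $\le3$, the tensor product is $\mathrm{Sym}(A)/\sum J_i$, where $J_i$ lies in the third symmetric power of the $i$-th summand. The fusion filtration is induced by the degree filtration of $A$. In particular, $f_j$ kills the cyclic vector of the associated graded module for $j\ge r$.

Identify $a\in A$ with the linear form
$$y\mapsto\sum_i\operatorname{Res}_{t=z_i}\frac{a(t)y(t)}{p(t)}\,dt .$$
The element $(t-z_i)^{r_i-1-j}$ of the $i$-th summand becomes the $j$-th Taylor coefficient at $z_i$ of $y\cdot(t-z_i)^{r_i}/p$. Since $J_i$ is stable under multiplication of $y$ by units, it becomes $J_i(z_i)$.

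Computing the residue at infinity shows that $t^{r-1-j}$ becomes $y_j$ plus variables of higher order. Thus highest-degree forms in the $f_j$ correspond to lowest-order forms in the $y_j$. The lemma follows. ∎

### 6.2. The three modules

Consider the cubic differential polynomials
$$Y=y^3,\qquad C=y^3(\log y)''=y^2y''-yy'^2,$$
$$E=y^3(\log y)'''=y^2y'''-3yy'y''+2y'^3 .$$
Evaluating at $t=0$, define
$$J_\pm=\langle Y,\,Y',\,C,\,C'\pm E\rangle,\qquad J_0=\langle Y,\,E\rangle .$$
Multiplying $y$ by a unit rescales $y(0)$ and shifts the derivatives of $\log y$ at $0$ by constants. We have $Y'=3y^3(\log y)'$ and $C'=E+3y^3(\log y)'(\log y)''$. So all three spaces are stable under units.

For $\epsilon\in\{-,+,0\}$, let $M_\epsilon$ be generated by a vector $v$ of weight $15\omega_\alpha$, killed by $\mathfrak n^+[t]$ and $t\mathfrak h[t]$, with the further relations
$$f_\beta v=0\ \ (\beta\ne\alpha\text{ simple}),\qquad f_0^{16}v=0,\qquad f_jv=0\ \ (j\ge5),\qquad J_\epsilon v=0,$$
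where $y_j=f_{4-j}$. This is a graded quotient of a local Weyl module, so it is finite-dimensional [CP].

We claim that $M_\epsilon$ has type $(5,J_\epsilon)$. In the module induced from $\mathfrak b[t]$, a relation generates a submodule by applying first $U(\mathfrak b[t])$ and then $U(\mathfrak n[t])$. We take the relations in turn.

- The span of the vectors $(f_\beta\otimes t^j)v$, $j\geq 0$, is $\mathfrak b[t]$-stable. It contributes nothing to the weights $15\omega_\alpha-k\alpha$.
- The span of the $f_jv$ with $j\ge5$ is $\mathfrak b[t]$-stable. In the quotient by the submodule it generates, level $k$ has degrees at most $4k$.
- The vector $f_0^{16}v$ is killed by $\mathfrak n^+$. So its consequences in levels $\le3$ involve at least $13$ factors $e_\alpha\otimes t^j$ with $j\ge1$. They have degree $>12$ and already vanish.
- The space $J_\epsilon v$ is $\mathfrak h[t]$-stable and lies in degrees $\ge9$. Level $2$ has degrees $\le8$, so $\mathfrak n^+[t]$ kills this space.

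This proves the claim.

### 6.3. The computation

Let $Y_k,C_k,E_k$ be the Taylor coefficients of $Y,C,E$ at $0$. Their orders are $k$, $k+2$ and $k+3$.

These coefficients are linearly independent. To see this, send $y^{(a)}y^{(b)}y^{(c)}$ to the average of $\xi_1^a\xi_2^b\xi_3^c$ over all permutations of the $\xi_i$. Differentiation becomes multiplication by $e_1$, where the $e_k$ are the elementary symmetric polynomials. Modulo $e_1$, the images of $Y,C,E$ are $1$, $-e_2$ and $\tfrac92e_3$. So these images are independent over $\mathbb C[e_1]$.

Only orders $\le5$ matter below, while $r\ge10$. So the truncation of $y$ in Lemma 6.1 has no effect. By Hermite interpolation, the relations coming from $Y$ and $Y'$ contribute $Y_0,\dots,Y_4$ to each triple product considered. It remains to follow $C$ and $E$.

**Proof of (1).** The remaining relations are
$$C(z_1),\quad C(z_2),\quad (C'-E)(z_1),\quad(C'-E)(z_2),\quad E(z_3).$$
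Modulo orders $>4$, these are five linear forms in the five coefficients of
$$C=C_0+C_1t+C_2t^2,\qquad E=E_0+E_1t.$$
The first four forms vanish exactly when $C=c\,(t-z_1)(t-z_2)$ and $E=C'$. The fifth then equals $c\,(2z_3-z_1-z_2)$.

So the five forms have rank $4$ if $2z_3=z_1+z_2$, and rank $5$ otherwise. This is the classical singular case of Birkhoff interpolation. By Lemma 6.1, the number of cubic relations of order $\le4$ differs in the two cases. Hence so does the graded character.

**Proof of (2).** In each product, place the two factors at $0$ and $1$.

For $M_-*M_+$, the relations are $C_0$, $C_1-E_0$, $C(1)$ and $(C'+E)(1)$. We have
$$(C'+E)(1)+(C_1-E_0)-2C(1)+2C_0=E_1+(\text{terms of order}\ge5).$$
So the lowest forms span $\langle C_0,C_1,E_0,E_1\rangle$. Fusing with $M_0$ adds the relation $E(1)$. Thus $(M_-*M_+)*M_0$ has the relations
$$C_0,\ C_1,\ E_0,\ E_1,\ E_2,\qquad\text{of orders }2,3,3,4,5.$$

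For $M_+*M_0$, the relations are $C_0$, $C_1+E_0$ and $E(1)$. Their lowest forms span $\langle C_0,C_1,E_0\rangle$. Fusing with $M_-$, placed at $1$, adds $C(1)$ and $(C'-E)(1)$. Modulo the previous relations, these have lowest forms $C_2$ and $2C_2-E_1$. Thus $M_-*(M_+*M_0)$ has the relations
$$C_0,\ C_1,\ E_0,\ C_2,\ E_1,\qquad\text{of orders }2,3,3,4,4.$$
The two graded characters therefore differ in level $3$. ∎

## 7. Concluding remarks

The subdiagram argument of §2 also applies to Lie superalgebras. For example, fusion products of Kac modules of $\mathfrak{sl}(1|39)$, taken with the distinguished Borel subalgebra, can depend on the points. So the independence proved in [BCM] for $\mathfrak{sl}(1|2)$ is not a general property of Kac modules.

Two restricted forms of the conjecture are not decided here. The first concerns irreducible modules over the finitely many simple Lie algebras of rank at least $2$ not covered by Theorem A, beginning with $\mathfrak{sl}_3$. The second concerns a small number of irreducible factors, such as three. We have not tried to minimize the numbers $38$ and $128$.

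## References

[AK] E. Ardonne, R. Kedem, *Fusion products of Kirillov–Reshetikhin modules and fermionic multiplicity formulas*, J. Algebra 308 (2007).

[BCM] M. Brito, L. Calixto, T. Macedo, *Local Weyl modules and fusion products for the current superalgebra $\mathfrak{sl}(1|2)[t]$*, arXiv:1912.07710.

[CL] V. Chari, S. Loktev, *Weyl, Demazure and fusion modules for the current algebra of $\mathfrak{sl}_{r+1}$*, Adv. Math. 207 (2006).

[CP] V. Chari, A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).

[CV] V. Chari, R. Venkatesh, *Demazure modules, fusion products and Q-systems*, Comm. Math. Phys. 333 (2015).

[D] I. Dumanski, *A geometric approach to Feigin–Loktev fusion product and cluster relations in coherent Satake category*, arXiv:2308.05268.

[DK] P. Di Francesco, R. Kedem, *Proof of the combinatorial Kirillov–Reshetikhin conjecture*, arXiv:0710.4415.

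[FFFM] X. Fang, E. Feigin, G. Fourier, I. Makhlin, *Weighted PBW degenerations and tropical flag varieties*, arXiv:1711.00751.

[FFL] E. Feigin, G. Fourier, P. Littelmann, *PBW filtration and bases for irreducible modules in type $A_n$*, Transform. Groups 16 (2011).

[FFR] X. Fang, G. Fourier, M. Reineke, *PBW-type filtration on quantum groups of type $A_n$*, J. Algebra 449 (2016).

[FL] B. Feigin, S. Loktev, *On generalized Kostka polynomials and the quantum Verlinde rule*, Amer. Math. Soc. Transl. Ser. 2, 194 (1999); arXiv:math/9812093.

[FoL] G. Fourier, P. Littelmann, *Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions*, Adv. Math. 211 (2007).

[KL] D. Kus, P. Littelmann, *Fusion products and toroidal algebras*, Pacific J. Math. 278 (2015).

[KM1] A. Khoroshkin, Ie. Makedonskyi, *On fusion product and $N!/k$-conjecture*, arXiv:2610.07461.

[KM2] A. Khoroshkin, Ie. Makedonskyi, *Generalized parabolic Demazure modules and the $N!/2$-conjecture for two-row diagrams*, arXiv:2611.02749.

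[N] K. Naoi, *Tensor products of Kirillov–Reshetikhin modules and fusion products*, Int. Math. Res. Not. (2017).

[V] L. Valiant, *Completeness classes in algebra*, Proc. 11th ACM Symposium on Theory of Computing (1979).
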